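\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\tors}{\mathrm{tors}}

\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cor}{cor}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\title[Torsors potentially violate the Hasse principle]{Potential failure of the Hasse principle for torsors and subvarieties of abelian varieties}
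\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every nontrivial torsor under an abelian variety $A$ over a number field $K$ violates the Hasse principle over some finite extension of $K$. If the Tate--Shafarevich group of $A$ is finite, we construct a single algebraic extension of $K$, algebraically closed at every place, over which no nontrivial $K$-torsor under $A$ acquires a point. We also construct such an extension, unconditionally, for any closed subvariety of an abelian variety which has no point over some $p$-adic completion of $K$. The proofs use Poitou--Tate duality and linear systems on an auxiliary curve to prescribe all the local components of a cohomology class over a suitable extension of $K$.
\end{abstract}
\maketitle

\section{Introduction}

A variety over a number field $K$ can be given points at every place by enlarging $K$, but it may gain a rational point in the process. The extreme case is a field over which no local obstruction survives at all.

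\begin{defn}
An algebraic extension $\Omega/K$ is \emph{locally algebraically closed} if $\Omega\cdot K_v=\overline{K_v}$ for every place $v$ of $K$ and every $K$-embedding $\Omega\to\overline{K_v}$.
\end{defn}

Equivalently, $\Omega$ has no real place and all of its henselizations are algebraically closed.

Clark~\cite{Cla09} calls a variety $X/K$ a \emph{potential Hasse principle violation} if there is a finite extension $L/K$ such that $X$ has points over every completion of $L$ but not over $L$. He conjectures that every curve of positive genus without rational points has this property. Using theorems of Faltings and Frey, he proves it when the gonality of the curve is large compared with the degrees of its local points. This method needs $X$ to have only finitely many points of a suitable degree.

For torsors under an abelian variety $A$, the question is whether a nonzero class in the Weil--Ch\^atelet group $H^1(K,A)$ restricts to a nonzero element of the Tate--Shafarevich group $\Sha(A/L)$ for some $L$. Clark and Sharif~\cite{CS10} construct many such classes for every elliptic curve, and deduce that $\Sha(A/L)$ is unbounded in extensions of any fixed degree greater than one. Creutz~\cite{Cre11} does the same in prime degree for a class of principally polarized abelian varieties. In both papers the torsors are constructed for the purpose, and are not given in advance.

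One could also try to control the points of $A$ over $L$. Mazur and Rubin~\cite{MR18} find many extensions with $A(L)=A(K)$ for simple abelian varieties whose endomorphisms are defined over $K$. Their extensions have degree a power of a large prime and are split at the prescribed places, while here the completions must grow. In field arithmetic, the henselizations of a pseudo algebraically closed (PAC) field are known to be separably closed~\cite{FJ}, and Geyer and Jarden~\cite{GJ01} give transcendental counterexamples to the converse.

Our main result handles all places, and infinitely many torsors, at once.

\begin{thm}\label{thm:main}
Let $A$ be an abelian variety over a number field $K$, and let $H$ be a subgroup of $H^1(K,A)$. Suppose either that $H\cap\Sha(A/K)=0$ or that $\Sha(A/K)$ is finite. Then there is a locally algebraically closed extension $\Omega/K$ such that the restriction map
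\[
H\to H^1(\Omega,A)
\]
is injective.
\end{thm}

For example, if $A/\QQ$ is an elliptic curve with $L(A,1)\neq0$, then $\Sha(A/\QQ)$ is finite by Kolyvagin's theorem, and the whole group $H^1(\QQ,A)$ injects into $H^1(\Omega,A)$. When $H\neq 0$, the field $\Omega$ is not PAC. We claim no priority for the bare existence of such algebraic fields; see~\cite{Sol26} for recent work on the problems in~\cite{FJ}.

The proof of Theorem~\ref{thm:main} is completed in Section~\ref{sec:main}. It rests on the reciprocity law: the local Tate pairings of a point of $A(L)$ with a class in $H^1(L,A^t)$ sum to zero. A class which is nontrivial at only one place $w$ therefore restricts the image of $A(L)$ in $A(L_w)$. We construct $L$ together with enough such classes to force every point of $A(L)$ to be very nearly $K_v$-rational at $w$, however large $L_w/K_v$ is. This requires no bound on the rank of $A(L)$.

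The classes are supplied by Theorem~\ref{thm:prescribe}, which is an analogue, with a variable field, of the theorem on the existence of numbers with given Hilbert symbols \cite[III.2.2]{Ser73}. Poitou--Tate duality gives a class with the right components at the chosen places, but with unwanted components at some auxiliary primes. Its corestriction to $K$ has the same unwanted components. We realize both classes at closed points of a curve and take the difference of these points. Moving this divisor in a linear system cancels the unwanted components and produces a closed point whose residue field is $L$.

The same argument answers the question above for torsors of every dimension, with no hypothesis on $\Sha(A/K)$.

\begin{cor}\label{cor:torsors}
Let $A$ be an abelian variety over a number field $K$. Every nonzero class in $H^1(K,A)$ restricts to a nonzero element of $\Sha(A/L)$ for some finite extension $L/K$. If $\Sha(A/K)$ is finite, then every finite subgroup of $H^1(K,A)$ restricts injectively into $\Sha(A/L)$ for some finite extension $L/K$.
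\end{cor}

Finally, in Section~\ref{sec:subvarieties}, we pass from torsors to arbitrary subvarieties.

\begin{thm}\label{thm:subvarieties}
Let $X$ be a closed subvariety of an abelian variety over a number field $K$, and suppose that $X(K_v)=\emptyset$ for some finite place $v$. Then $X(\Omega)=\emptyset$ for some locally algebraically closed extension $\Omega/K$. If $X$ is geometrically integral, then it is a potential Hasse principle violation.
\end{thm}

We do not treat subvarieties, other than torsors, which lack local points only at real places.

\section{Duality, Reciprocity, and Torsors}

All local fields have characteristic zero and may be archimedean. The dual of an abelian variety $A$ is denoted by $A^t$. If $\alpha$ is a cohomology class over a number field, then $\alpha_v$ is its localization at the place $v$. For a finite extension $E/K$, corestriction satisfies $(\Cor\alpha)_v=\sum_{u|v}\Cor\alpha_u$.

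\subsection{Local duality}

\begin{thm}[Tate]\label{thm:tate}
Let $A$ be an abelian variety over a local field $k$. There is a pairing
\[
\langle\cdot,\cdot\rangle: A(k)\times H^1(k,A^t)\to\QQ/\ZZ
\]
which identifies $H^1(k,A^t)$ with the group of continuous characters of finite order of $A(k)$.
\end{thm}
\begin{proof}
See \cite[I.3.4 and I.3.7]{Mil06}.
\end{proof}

A homomorphism $q$ and its dual $q^t$ are adjoint for this pairing. If $F/k$ is finite, then $\langle x,\Cor\gamma\rangle=\langle x,\gamma\rangle$ for $x\in A(k)$ and $\gamma\in H^1(F,A^t)$. If $k$ is $p$-adic, then $A(k)$ is profinite and has an open subgroup isomorphic to a power of $\ZZ_p$. In all cases, $H^1(k,A^t)$ has only finitely many elements of prime order.

\begin{lem}\label{lem:lang}
If $A$ has good reduction over a $p$-adic field $k$, then no nonzero class in $H^1(k,A)$ is split by an unramified extension.
\end{lem}
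\begin{proof}
See \cite[I.3.8]{Mil06}.
\end{proof}

For any field $k$ of characteristic zero we have the Kummer sequence
\begin{equation}\label{eq:kummer}
0\to A(k)\otimes\QQ/\ZZ\to H^1(k,A_{\tors})\to H^1(k,A)\to0,
\end{equation}
whose middle term is the direct limit of the groups $H^1(k,A[N])$. The first term is divisible. It is zero if $k$ is an archimedean local field and is $p$-primary if $k$ is $p$-adic.

\begin{lem}\label{lem:unramified}
Suppose that $A$ has good reduction over a $p$-adic field $k$ and that $p\nmid N$. Then every unramified class in $H^1(k,A[N])$ maps to zero in $H^1(k,A_{\tors})$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:lang}, the image lies in the $p$-primary group $A(k)\otimes\QQ/\ZZ$, and it is killed by $N$.
\end{proof}

In particular, over a number field, a class with coefficients in $A_{\tors}$ or in $A$ vanishes at all but finitely many places.

\subsection{Global duality}
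Let $A$ be an abelian variety over a number field $K$. The reciprocity law for the Brauer group gives
\begin{equation}\label{eq:reciprocity}
\sum_v\langle x,\alpha_v\rangle=0\qquad\text{for all }x\in A(K)\text{ and }\alpha\in H^1(K,A^t).
\end{equation}
For a finite set $\Sigma$ of places, let $G_\Sigma$ be the Galois group of the maximal extension unramified outside $\Sigma$.

\begin{thm}[Poitou--Tate]\label{thm:PT}
Suppose that $\Sigma$ contains the infinite places, the places of bad reduction, and the places dividing $N$. The groups $H^1(G_\Sigma,A[N])$ and $H^1(G_\Sigma,A^t[N])$ are finite. Their images in $\bigoplus_{v\in\Sigma}H^1(K_v,A[N])$ and $\bigoplus_{v\in\Sigma}H^1(K_v,A^t[N])$ are exact annihilators of each other under the sum of the local cup product pairings.
\end{thm}
\begin{proof}
See \cite[I.4.10 and I.4.15]{Mil06}.
\end{proof}

Let $\widehat{\Sel}(A)$ be the inverse limit of the $N$-Selmer groups of $A$, and let $T\Sha(A)$ be the torsion-free group $\varprojlim\Sha(A/K)[N]$. There is an exact sequence
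\begin{equation}\label{eq:selmer}
0\to A(K)\otimes\widehat{\ZZ}\to\widehat{\Sel}(A)\to T\Sha(A)\to0.
\end{equation}

\begin{thm}[Cassels--Tate]\label{thm:CT}
Suppose that $(x_v)\in\prod_vA(K_v)$ satisfies $\sum_v\langle x_v,\alpha_v\rangle=0$ for every $\alpha\in H^1(K,A^t)$. Then some element of $\widehat{\Sel}(A)$ has localization $x_v$ at every finite place $v$.
\end{thm}
\begin{proof}
This is the dual form of the main theorem of \cite{GAT07}, which does not assume that $\Sha(A/K)$ is finite.
\end{proof}

\subsection{Torsors under finite group schemes}
Let $M$ be a finite commutative group scheme over $K$. If $Y\to W$ is an $M$-torsor and $x\in W(k)$, we call $[Y_x]\in H^1(k,M)$ the \emph{class of $Y$ at $x$}. We need the Godeaux--Serre construction~\cite{Ser58}.

\begin{lem}\label{lem:versal}
There are an integer $r\geq2$, a finite surjective morphism $\PP^r\to W$ of projective $K$-varieties, and a smooth open subset $W^\circ\subseteq W$ whose complement has codimension at least $2$, with the following properties.
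\begin{enumerate}[(a)]
\item Over $W^\circ$, the morphism is an $M$-torsor.
\item For every field $k\supseteq K$ and $b\in H^1(k,M)$, there is a finite surjective morphism $\pi_b:\PP^r_k\to W_k$ such that $x\in W^\circ(k)$ lies in $\pi_b(\PP^r(k))$ if and only if the class at $x$ is $b$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $V$ be the sum of three copies of the regular representation of $M$. The action on $\PP(V)$ is free outside a closed subset of codimension at least $2$. Set $W:=\PP(V)/M$, and let $W^\circ$ be the image of the free locus. The twist of $\PP(V)$ by $b$ is the projective space of the twisted vector space, and it maps to $W_k$. Its fiber over $x$ has a $k$-point exactly when the class at $x$ is $b$; see \cite[\S2.2]{Sko01}.
\end{proof}

\begin{lem}\label{lem:krasner}
Let $k\supseteq K$ be a local field and let $Z\to V$ be an \'etale morphism of smooth $k$-varieties. Then the image of $Z(k)$ is open in $V(k)$. If $Z\to V$ is also finite and $Y\to Z$ is an $M$-torsor, then the isomorphism class of the pair $(Z_y,Y_y)$ is a locally constant function of $y\in V(k)$.
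\end{lem}
\begin{proof}
The first claim is the inverse function theorem. For the second, apply the first to the finite \'etale $V$-scheme of isomorphisms between $(Z,Y)$ and a fixed fiber.
\end{proof}

\section{Global classes with prescribed local components}

In this section, $E/K$ is a finite extension of number fields, $B$ is an abelian variety over $E$, and the groups $G_\Sigma$ are taken over $E$. We show that finitely many local components of a class over $E$ can be prescribed, at the cost of some auxiliary primes. The arguments are variants of those in \cite[\S3]{Sto07} and~\cite{Cre12}. We give them because we need to control the auxiliary primes.

\begin{lem}\label{lem:tatemodule}
Let $\ell$ be a prime and let $\Lambda$ be the $\ell$-adic Tate module of $B$. Let $\Sigma$ be a finite set of places of $E$ containing the infinite places, the places of bad reduction, and the places above $\ell$. If a continuous cocycle $s:G_\Sigma\to\Lambda$ satisfies
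\[
s(g)\in(g-1)\Lambda\qquad\text{for all }g\in G_\Sigma,
\]
then $s$ is a coboundary. In particular, an element of $\widehat{\Sel}(B)$ which vanishes at every finite place is zero.
\end{lem}
\begin{proof}
The cocycle vanishes on the elements which act trivially on $\Lambda$, so it factors through the image $\Gamma$ of $G_\Sigma$ in $\operatorname{Aut}(\Lambda)$. By Bogomolov's theorem~\cite{Bog80}, $\Gamma$ contains a scalar $\lambda\neq1$. Since $\lambda$ is central, $(\lambda-1)s(g)=(g-1)s(\lambda)$ for all $g$. Thus $s(g)=(g-1)x$ for a fixed $x\in\Lambda\otimes\QQ$. Now let $g$ be a Frobenius element at a place outside $\Sigma$. It does not have $1$ as an eigenvalue, so $(g-1)x\in(g-1)\Lambda$ implies $x\in\Lambda$.

The $\ell$-part of an element of $\widehat{\Sel}(B)$ lies in $H^1(G_\Sigma,\Lambda)$. If it vanishes at every finite place, then the displayed condition holds for all Frobenius elements. These are dense and the condition is closed, so it holds for all $g$.
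\end{proof}

\begin{prop}\label{prop:approx}
Let $\Sigma$ be a finite set of places of $E$, and let $g_u\in H^1(E_u,B_{\tors})$ for $u\in\Sigma$. There exist $b\in H^1(E,B_{\tors})$ and a finite set $Q$ of finite places of $E$, disjoint from $\Sigma$, such that
\begin{enumerate}[(i)]
\item $b_u=g_u$ for $u\in\Sigma$, and $b_u=0$ for $u\notin\Sigma\cup Q$;
\item the places in $Q$ have local degree one over $K$ and lie above distinct places of $K$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose $N\geq 2$ such that every $g_u$ comes from $H^1(E_u,B[N])$, and use the same name for a preimage. Enlarge $\Sigma$, setting $g_u=0$ at the new places, until it satisfies the hypothesis of Theorem~\ref{thm:PT}. For $j\geq1$, define
\[
R_j:=\{s\in H^1(G_\Sigma,B^t[N^j]): s(g)\in(g-1)B^t[N^j]\text{ for all }g\in G_\Sigma\}.
\]
These finite groups form an inverse system under multiplication by $N$ on the coefficients. By Lemma~\ref{lem:tatemodule}, applied to $B^t$ and the primes dividing $N$, the limit is zero. Hence we can fix $j$ such that $R_j\to R_1$ is the zero map.

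If $s\in H^1(G_\Sigma,B^t[N^j])$ is not in $R_j$, then $s_u\neq0$ for a set of places $u$ of positive density, by the Chebotarev density theorem. The places of local degree one over $K$ have density one. As there are only finitely many $s$, we can choose a set $Q$, disjoint from $\Sigma$ and satisfying (ii), such that every $s\notin R_j$ is nonzero at some place of $Q$.

Let $g_u'$ be the image of $g_u$ in $H^1(E_u,B[N^j])$. By Theorem~\ref{thm:PT}, the family $(g'_u)_{u\in\Sigma}$ comes from $H^1(G_{\Sigma\cup Q},B[N^j])$ provided that it is orthogonal to every $s\in H^1(G_{\Sigma\cup Q},B^t[N^j])$ which vanishes at the places of $Q$. Such an $s$ is unramified at $Q$, so it lies in $R_j$. Its pairing with $(g'_u)$ equals the pairing of its image in $R_1$ with $(g_u)$, which is zero. We obtain a global class, and its image $b$ in $H^1(E,B_{\tors})$ vanishes outside $\Sigma\cup Q$ by Lemma~\ref{lem:unramified}.
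\end{proof}

\section{Removing the Auxiliary Primes}

We now show that the set $Q$ in Proposition~\ref{prop:approx} can be eliminated if we are free to choose the field.

\begin{thm}\label{thm:prescribe}
Let $B$ be an abelian variety over a number field $K$. Let $S$ be a finite set of places of $K$, and let $F_v/K_v$ be a finite extension for each $v\in S$. Let $T\subseteq S$ consist of finite places, and let $\gamma_v\in H^1(F_v,B)$ for $v\in T$. Suppose that there is $\alpha\in H^1(K,B)$ with
\[
\alpha_v=\Cor\gamma_v\quad\text{for }v\in T,\qquad\alpha_v=0\quad\text{for }v\notin T.
\]
Then there exist a finite extension $L/K$ and $\beta\in H^1(L,B)$ satisfying the following conditions:
\begin{enumerate}[(i)]
\item for every $v\in S$ and every place $w|v$ of $L$, the field $F_v$ embeds in $L_w$ over $K_v$;
\item for every $v\in T$ there are a place $w_v|v$ and a $K_v$-isomorphism $L_{w_v}\simeq F_v$ taking $\beta_{w_v}$ to $\gamma_v$, and $\beta$ vanishes at every place of $L$ other than the $w_v$;
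\item above every finite place $v\notin S$ there is a place of $L$ unramified over $v$.
\end{enumerate}
\end{thm}

The existence of $\alpha$ is necessary for (ii), since we can take $\alpha=\Cor\beta$.

We keep the notation of the theorem for the rest of this section. Using \eqref{eq:kummer}, lift $\alpha$ to $a\in H^1(K,B_{\tors})$. There are only finitely many $v\notin T$ with $a_v\neq0$, and they are finite places. Add them to $T$ and to $S$, with $\gamma_v=0$, and add the infinite places to $S$. Set $F_v:=K_v$ wherever $F_v$ has not been specified. It suffices to prove the theorem for the enlarged sets, because (ii) gives a place of degree one above each finite place that was added to $S$. Thus we assume that $S$ contains the infinite places and that $a_v=0$ for $v\notin T$.

\subsection{Four classes which cancel locally}
Consider four pairs $(E_i,b_i)$, where $E_i/K$ is a finite extension and $b_i$ is a cohomology class over $E_i$. A \emph{branch at $v$} is a pair $(i,u)$, where $u$ is a place of $E_i$ above $v$. We call it \emph{positive} if $i\in\{1,2\}$ and \emph{negative} if $i\in\{3,4\}$. Its \emph{type} is the $K_v$-isomorphism class of the pair $(E_{i,u},b_{i,u})$.

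\begin{lem}\label{lem:four}
There exist $N\geq1$, a finite set of places $S_1\supseteq S$, and four pairs $(E_i,b_i)$ with $b_i\in H^1(E_i,B[N])$ and $(E_2,b_2)=(K,0)$, such that the following hold.
\begin{enumerate}[(a)]
\item At each $v\in T$ there are two distinguished branches. One is positive of type $(F_v,g_v)$, where $g_v$ lifts $\gamma_v$. The other is negative of type $(F_v,0)$.
\item At each $v\in S_1$, the undistinguished branches can be matched in pairs, each consisting of a positive and a negative branch of the same type.
\item If $(i,u)$ is a branch at $v\notin S_1$, then $b_{i,u}$ maps to zero in $H^1(E_{i,u},B)$.
\end{enumerate}
\end{lem}
\begin{proof}
We first work with coefficients in $B_{\tors}$. For $v\in T$, lift $\gamma_v$ to $g_v\in H^1(F_v,B_{\tors})$. Then $\Cor g_v-a_v$ lies in $B(K_v)\otimes\QQ/\ZZ$. This group is divisible, so $B(F_v)\otimes\QQ/\ZZ$ maps onto it under corestriction. We can therefore choose the lift so that $\Cor g_v=a_v$.

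By weak approximation and Krasner's lemma, there is a finite extension $E/K$ which has a place $\tilde v$ with completion $F_v$ above each $v\in T$. Apply Proposition~\ref{prop:approx} to the set of all places of $E$ above $T$, prescribing $g_v$ at $\tilde v$ and zero at the other places. We obtain $b$ and $Q$. Set $c:=\Cor b-a$ and
\[
(E_1,b_1):=(E,b),\quad(E_2,b_2):=(K,0),\quad(E_3,b_3):=(E,0),\quad(E_4,b_4):=(K,c).
\]
Let $S_1$ consist of $S$ and the places below $Q$.

For $v\in T$, distinguish the branches $(1,\tilde v)$ and $(3,\tilde v)$. If $v$ is not below $Q$, then $c_v=0$ and every undistinguished branch carries the zero class. We match $(1,u)$ with $(3,u)$ and $(2,v)$ with $(4,v)$. If $v$ is below $u_0\in Q$, then $E_{u_0}=K_v$ and $b$ vanishes at the other places above $v$, so $c_v=b_{u_0}$. In this case we match $(1,u_0)$ with $(4,v)$, $(2,v)$ with $(3,u_0)$, and $(1,u)$ with $(3,u)$ for $u\neq u_0$.

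Finally, lift $b$ and $c$ to classes with coefficients in $B[N]$. Parts (a) and (b) involve only finitely many equalities of classes, so they hold for the lifts after $N$ is replaced by a multiple. Part (c) holds for any lifts.
\end{proof}

We fix these data, and set
\[
M:=B[N],\qquad n:=|M|\prod_{v\in S_1}[F_v:K_v],
\]
where $|M|$ is the order of the group scheme $M$.

\subsection{A curve through the four classes}

\begin{prop}\label{prop:curve}
There exist an $M$-torsor $Y\to C$, where $Y$ and $C$ are smooth projective geometrically connected curves over $K$, and closed points $p_1,\ldots,p_4\in C$, with the following properties.
\begin{enumerate}[(a)]
\item The residue field of $p_i$ is $E_i$, and the class of $Y$ at $p_i$ is $b_i$.
\item Set $z:=p_1+p_2-p_3-p_4$. For $v\in T$, let $q_v$ and $q_v'$ be the closed points of $C_{K_v}$ given by the positive and negative distinguished branches, and for $v\notin T$ set $q_v=q_v'=0$. Then
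\[
z-q_v+q_v'\in n\Pic(C_{K_v})\qquad\text{for all }v\in S_1.
\]
\end{enumerate}
\end{prop}
\begin{proof}
We will parametrize curves satisfying (a) by a rational variety, and show that (b) holds on a nonempty open set at each $v\in S_1$.

Take $r$, $W$, and $W^\circ$ as in Lemma~\ref{lem:versal}, and fix a projective embedding of $W$. Set $d:=\sum_i[E_i:K]$. A point of the product of Weil restrictions $\prod_iR_{E_i/K}\PP^r$ determines, through the maps $\pi_{b_i}$, a morphism from a base change of $\Spec\prod_iE_i$ to $W$. Let $\UU$ be the open set where this morphism is a closed immersion into $W^\circ$. Geometrically, this asks that $d$ points of $W$ be distinct and lie in $W^\circ$, so $\UU$ is nonempty.

Any set of at most $d$ distinct points imposes independent conditions on forms of degree $d$, and its ideal sheaf is generated by such forms. Thus the $(r-1)$-tuples of forms of degree $d$ vanishing at our $d$ points form a vector bundle over $\UU$. Let $\VV$ be the open subset of this bundle on which the forms have no common zero on $W\setminus W^\circ$ and meet transversally on $W^\circ$. Since $W\setminus W^\circ$ has codimension at least $2$, Bertini's theorem shows that $\VV$ is nonempty. It is a smooth $K$-rational variety, so it satisfies weak approximation.

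A point of $\VV$ gives a smooth projective curve $C\subseteq W^\circ$. Its preimage $Y$ in $\PP^r$ is an $M$-torsor over $C$. As $Y$ is the intersection of $r-1$ hypersurfaces in $\PP^r$, it is geometrically connected, and so is $C$. For every point of $\VV(K)$, part (a) holds by Lemma~\ref{lem:versal}(b).

Now fix $v\in S_1$. Over $\VV_{K_v}$, each branch at $v$ defines a relative divisor on the universal curve. The signed sum of the undistinguished branches has degree zero, so it defines a section $\delta_v$ of the relative Jacobian $J$. Set
\[
U_v:=\{y\in\VV(K_v):\delta_v(y)\in nJ_y(K_v)\}.
\]
Multiplication by $n$ is \'etale, so $U_v$ is open by Lemma~\ref{lem:krasner}.

We claim that $U_v$ is nonempty. The set $\UU(K_v)$ is nonempty, so we can choose distinct closed points of $W^\circ_{K_v}$, one for each distinguished branch and one for each matched pair, whose residue fields and classes have the corresponding types. By Bertini's theorem, there are $r-1$ forms of degree $d$ over $K_v$ which transversally cut out a projective curve $C_v\subseteq W^\circ_{K_v}$ through these points. Consider a matched pair, and let $x\in C_v(k)$ be its point, where $k$ is the residue field. Since $C_v$ is smooth, $x$ is not isolated in $C_v(k)$. If $x'\neq x$ is close enough to $x$, then $x'$ defines a new closed point with residue field $k$, and the class at $x'$ equals the class at $x$. Also, the difference of these two closed points is close to zero in the group of $K_v$-points of the Jacobian of $C_v$, so it is divisible by $n$ there. Assign $x$ to the positive branch of the pair and $x'$ to the negative one. Do this for every pair, and lift all the points using Lemma~\ref{lem:versal}(b). Together with the forms defining $C_v$, they give a point of $U_v$.

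By weak approximation, some point of $\VV(K)$ lies in $U_v$ for every $v\in S_1$. The resulting curve $C$ has the rational point $p_2$, so every $K_v$-point of its Jacobian is represented by a divisor on $C_{K_v}$. This proves (b).
\end{proof}

\subsection{Moving the divisor}

\begin{lem}\label{lem:moving}
Let $k$ be a field of characteristic zero, and let $\pi:C'\to C''$ be a finite morphism of smooth projective connected curves over $k$, not necessarily geometrically connected. Let $Z\subseteq C''$ be a finite set of closed points. If $D'$ is a divisor on $C'$ of sufficiently large degree, then $\pi_*D'$ is linearly equivalent to a reduced effective divisor, disjoint from $Z$, each of whose points lifts to a point of $C'$ with the same residue field.
\end{lem}
\begin{proof}
The divisor $D'$ has the same degree on all geometric components of $C'$, so we may assume that it is very ample. Over $\overline k$, a general member of $|D'|$ is reduced and avoids $\pi^{-1}(Z)$. The pairs of distinct points with the same image under $\pi$ form a variety of dimension at most one, and each pair imposes two conditions on $|D'|$. Hence a general member contains no such pair. Since $k$ is infinite, there is a member over $k$ with these properties, and $\pi$ maps it isomorphically onto its image.
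\end{proof}

We finish by approximating local members of a linear system by a closed point, as in \cite{MB90} and~\cite{CT00}.

\begin{proof}[Proof of Theorem~\ref{thm:prescribe}]
Take $Y\to C$ and $z$ as in Proposition~\ref{prop:curve}, and set $o:=p_2\in C(K)$. Let $\TT:=(Y\times B)/M$ be the $B$-torsor over $C$ induced by $Y$. It is smooth, projective, and geometrically connected. Choose a finite set $S_2\supseteq S_1$ such that for $v\notin S_2$ we have $v\nmid N$, $B$ has good reduction at $v$, and $Y\to C$ extends to an \'etale torsor over a proper $\OO_v$-model of $C$. For such $v$, the class of $Y$ at any point over a finite extension of $K_v$ is unramified, so the class of $\TT$ at that point is zero by Lemma~\ref{lem:lang}.

For $v\in S_2$, we choose a smooth projective connected curve $C'_v$ which is finite over $C_{K_v}$. If $v\in S_1$, set $C_v':=Y_{F_v}$. If $v\in S_2\setminus S_1$, then by Lemma~\ref{lem:four}(c), every point of $C_{K_v}$ above $p_1,\ldots,p_4$ lifts to $\TT_{K_v}$ with the same residue field. In this case, use Bertini's theorem to choose $C'_v\subseteq\TT_{K_v}$ through these lifts and dominating $C_{K_v}$. Define
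\[
e_v:=\begin{cases}q_v&\text{if }v\in S,\\ o&\text{if }v\in S_2\setminus S.\end{cases}
\]

Let $m$ be a large multiple of $n$ and set $D:=z+mo$. We claim that for each $v\in S_2$, the class of $D-e_v$ is the pushforward of a divisor class on $C'_v$. This is clear if $v\notin S_1$, because every point in the support lifts. Suppose $v\in S_1$. The degree of $C'_v\to C_{K_v}$ divides $n$, so every element of $n\Pic(C_{K_v})$ is a pushforward. The divisor $q'_v$ is a pushforward, since it is zero or has type $(F_v,0)$. If $v\notin S$, then $F_v=K_v$, and $o$ is a pushforward as well. The claim now follows from Proposition~\ref{prop:curve}(b).

By Lemma~\ref{lem:moving}, for $m$ large and each $v\in S_2$, there is a reduced divisor $\Delta_v\in|D|(K_v)$ which is the sum of $e_v$ and of points which lift to $C'_v$ with the same residue field. By Lemma~\ref{lem:krasner}, there is an open neighborhood $U'_v$ of $\Delta_v$ in $|D|(K_v)$ whose members are isomorphic to $\Delta_v$, compatibly with the torsor $Y$. Use weak approximation to choose $\Delta_0\in|D|(K)$ lying in every $U'_v$.

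The members of $|D|$ with no geometric point of multiplicity one form a closed subset of dimension at most $(\deg D)/2$. For $m$ large, it has codimension at least $2$ and $|D|$ is base point free. A general line through $\Delta_0$ then misses this subset and is a base point free pencil. We obtain a morphism $\varphi:C\to\PP^1$ over $K$ with $\varphi^{-1}(0)=\Delta_0$, whose \'etale locus $C^\circ$ maps onto $\PP^1$. There is a finite set $S_3\supseteq S_2$ such that for $v\notin S_3$, the map $C^\circ\to\PP^1$ extends to an \'etale surjection onto $\PP^1_{\OO_v}$. For such $v$, every fiber of $\varphi$ over a $K_v$-point has a point over an unramified extension of $K_v$. For $v\in S_3\setminus S_2$, the set $\varphi(C^\circ(K_v))$ is open, and it is nonempty because $C$ has a rational point.

Hilbert's irreducibility theorem is compatible with weak approximation~\cite{Eke90}. Hence there is $t\in K$ such that
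\begin{itemize}
\item $\varphi^{-1}(t)=\Spec L$ for a field $L$;
\item $\varphi^{-1}(t)\in U'_v$ for $v\in S_2$;
\item $t\in\varphi(C^\circ(K_v))$ for $v\in S_3\setminus S_2$.
\end{itemize}
Let $\beta\in H^1(L,B)$ be the class of $\TT$ at this point.

For $v\in S_2$, the places of $L$ above $v$ correspond to the points of $\Delta_v$. If $v\in S$, each of these points is $q_v$ or lifts to $Y_{F_v}$, which proves (i). For $v\in T$, let $w_v$ correspond to $q_v$; it has type $(F_v,g_v)$, and $g_v$ lifts $\gamma_v$. Every other point of every $\Delta_v$ lifts to $Y$ or to $\TT$, so $\beta$ vanishes there. It vanishes at the places not above $S_2$ by the choice of $S_2$. This proves (ii). Finally, there is a place of degree one above each $v\in S_3\setminus S$, and an unramified place above each $v\notin S_3$. This proves (iii).
\end{proof}

\section{Proof of Main Theorem}\label{sec:main}

We first isolate a reason for the absence of rational points which can be carried up a tower of fields. It is a special kind of Brauer--Manin obstruction.

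\begin{defn}\label{def:obstructed}
Let $X$ be a closed subvariety of an abelian variety $A$ over a number field $K$. We say that $X$ is \emph{obstructed over $K$} if there are a finite set $T$ of finite places and finitely many classes $\alpha_j\in H^1(K,A^t)$, each vanishing at every place outside $T$, such that no point $(x_v)\in\prod_{v\in T}X(K_v)$ satisfies
\[
\sum_{v\in T}\langle x_v,\alpha_{j,v}\rangle=0\qquad\text{for all }j.
\]
For a finite extension $L/K$, we say that $X$ is obstructed over $L$ if $X_L\subseteq A_L$ is.
\end{defn}

If $X$ is obstructed over $K$, then $X(K)=\emptyset$ by \eqref{eq:reciprocity}. If $X(K_v)=\emptyset$ for a finite place $v$, then $X$ is obstructed, with $T=\{v\}$.

\begin{prop}\label{prop:persist}
Let $X_1,\ldots,X_h$ be closed subvarieties of abelian varieties over $K$, each obstructed over $K$. Let $S$ be a finite set of places, and let $F_v/K_v$ be a finite extension for each $v\in S$. Then there is a finite extension $L/K$, satisfying (i) and (iii) of Theorem~\ref{thm:prescribe}, over which every $X_i$ is obstructed.
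\end{prop}
\begin{proof}
The set $T$ in Definition~\ref{def:obstructed} can be enlarged, so we may use the same nonempty $T$ for every $X_i$. Set $F_v:=K_v$ for $v\in T\setminus S$. Let $X\subseteq A$ be one of the given subvarieties, with classes $\alpha_j$. Call a family $(\gamma_v)\in\prod_{v\in T}H^1(F_v,A^t)$ \emph{admissible} if some class in $H^1(K,A^t)$ has localization $\Cor\gamma_v$ at each $v\in T$ and vanishes elsewhere.

We claim that for every $(x_v)\in\prod_{v\in T}X(F_v)$ there is an admissible family with
\begin{equation}\label{eq:detect}
\sum_{v\in T}\langle x_v,\gamma_v\rangle\neq0.
\end{equation}
First suppose that $x_v\notin A(K_v)$ for some $v$. Since $A(K_v)$ is a closed subgroup of the profinite group $A(F_v)$, Theorem~\ref{thm:tate} gives $\gamma_v$ which is orthogonal to $A(K_v)$ but not to $x_v$. Then $\Cor\gamma_v=0$, and we take the other components to be zero. Now suppose that $x_v\in X(K_v)$ for all $v\in T$. Then $\sum_{v\in T}\langle x_v,\alpha_{j,v}\rangle\neq0$ for some $j$. Every character of $A(K_v)$ extends to $A(F_v)$, so there are classes $\gamma_v$ with $\Cor\gamma_v=\alpha_{j,v}$. This family is admissible and satisfies \eqref{eq:detect}, which proves the claim.

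Condition \eqref{eq:detect} is open and $\prod_{v\in T}X(F_v)$ is compact, so finitely many admissible families suffice for all $(x_v)$. Collect these families for all the $X_i$, and let $B$ be the product of the dual abelian varieties, with one factor for each family. Apply Theorem~\ref{thm:prescribe} to $B$ and the sets $T\subseteq S\cup T$. The places $w_v$ and the components of $\beta$ show that each $X_i$ is obstructed over $L$. Condition (iii) also holds for $v\in T\setminus S$, because there $L_{w_v}=K_v$.
\end{proof}

To apply this to a torsor $X$ under $A$, choose a finite extension $k/K$ and a trivialization $X_k\simeq A_k$. This gives an $A$-equivariant closed immersion
\[
X\to R_{k/K}X_k\simeq R_{k/K}A_k=:\widetilde A.
\]
Thus $X$ is the fiber of the quotient map $q:\widetilde A\to A':=\widetilde A/A$ over a point $y\in A'(K)$. We fix one such embedding for each torsor.

\begin{lem}\label{lem:torsors}
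A torsor $X$ under $A$ is obstructed over $K$ in each of the following cases:
\begin{enumerate}[(a)]
\item $X(K_v)=\emptyset$ for some place $v$;
\item $X(K)=\emptyset$ and $\Sha(A/K)$ is finite.
\end{enumerate}
\end{lem}
\begin{proof}
In (a), we may assume that $v$ is real. The group $q(\widetilde A(K_v))$ is open in $A'(K_v)$ and does not contain $y$. By Theorem~\ref{thm:tate}, there is $\gamma\in H^1(K_v,A'^t)$ with $q^t\gamma=0$ and $\langle y,\gamma\rangle\neq0$. By \eqref{eq:kummer} and Proposition~\ref{prop:approx}, there is $\alpha'\in H^1(K,A'^t)$ which equals $\gamma$ at $v$ and vanishes at the other infinite places. Let $T$ be the set of finite places where $\alpha'$ is nonzero. Then $\alpha:=q^t\alpha'$ vanishes outside $T$. For any $(x_u)\in\prod_{u\in T}X(K_u)$, reciprocity gives
\[
\sum_{u\in T}\langle x_u,\alpha_u\rangle=\sum_{u\in T}\langle y,\alpha'_u\rangle=-\langle y,\gamma\rangle\neq0.
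\]

Now we prove (b). Suppose that $\Sha(A/K)$ is finite and that $X$ is not obstructed. By compactness, there are points $x_v\in X(K_v)$, for all finite $v$, such that the character
\[
\alpha\mapsto\sum_{v\text{ finite}}\langle x_v,\alpha_v\rangle
\]
of $H^1(K,\widetilde A^t)$ kills every class which vanishes at the infinite places. This character is therefore induced by a character of the finite group $\bigoplus_{v|\infty}H^1(K_v,\widetilde A^t)$. By Theorem~\ref{thm:tate}, we can add points $x_v\in\widetilde A(K_v)$ at the infinite places so that the whole family is orthogonal to $H^1(K,\widetilde A^t)$. Theorem~\ref{thm:CT} gives $s\in\widehat{\Sel}(\widetilde A)$ with localization $x_v$ at every finite place. Then $q(s)=y$ in $\widehat{\Sel}(A')$ by Lemma~\ref{lem:tatemodule}.

By Poincar\'e reducibility, there is $\psi:\widetilde A\to A$ such that $(\psi,q):\widetilde A\to A\times A'$ is an isogeny. Since $T\Sha(\widetilde A)$ is torsion-free and $T\Sha(A)=0$, the map $T\Sha(\widetilde A)\to T\Sha(A')$ is injective. It follows from \eqref{eq:selmer} that $s\in\widetilde A(K)\otimes\widehat\ZZ$. As $q(\widetilde A(K))$ has finite index in $A'(K)$, we conclude that $y\in q(\widetilde A(K))$. Thus $X(K)\neq\emptyset$.
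\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose finite sets $S_0\subseteq S_1\subseteq\cdots$ whose union is the set of all places of $K$, with $S_0$ containing the infinite places and the places of bad reduction of $A$. Let $\Xi_j$ be the set of elements of $H$ of prime order which vanish at every place outside $S_j$. This set is finite, because $H\cap\Sha(A/K)$ is finite and each $H^1(K_v,A)$ has only finitely many elements of prime order.

We construct number fields $K=K_0\subseteq K_1\subseteq\cdots$ such that
\begin{enumerate}
\item every completion of $K_j$ above a place $v\in S_j$ contains all extensions of $K_v$ of degree at most $j$;
\item every torsor in $\Xi_j$ is obstructed over $K_j$;
\item above every $v\notin S_j$ there is a place of $K_j$ unramified over $v$.
\end{enumerate}
For $j=0$, conditions (1) and (3) are trivial, and (2) follows from Lemma~\ref{lem:torsors} and the hypothesis on $H$.

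Suppose that $K_j$ has been constructed, and let $\xi\in\Xi_{j+1}\setminus\Xi_j$. Then $\xi_v\neq0$ for some $v\notin S_j$. By (3) and Lemma~\ref{lem:lang}, $\xi$ is still nonzero at some place of $K_j$ above $v$. Together with (2), this shows that every torsor in $\Xi_{j+1}$ is obstructed over $K_j$. For each place $w$ of $K_j$ above a place $v\in S_{j+1}$, let $F_w$ be the compositum of $(K_j)_w$ with the finitely many extensions of $K_v$ of degree at most $j+1$. Apply Proposition~\ref{prop:persist} over $K_j$ to these fields and to the torsors in $\Xi_{j+1}$, and let $K_{j+1}$ be the resulting field. It satisfies (1) and (2). It satisfies (3) because an unramified place of $K_j$ above $v\notin S_{j+1}$ has an unramified extension to $K_{j+1}$.

By (1), the field $\Omega:=\bigcup_jK_j$ is locally algebraically closed. An element of $H$ of prime order lies in $\Xi_j$ for all large $j$, so by (2) it remains nonzero over every $K_j$, and hence over $\Omega$. The kernel of $H\to H^1(\Omega,A)$ is thus a torsion group with no element of prime order, so it is trivial.
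\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:torsors}]
Let $\xi\in H^1(K,A)$ be nonzero. If $\xi\in\Sha(A/K)$, take $L=K$. Otherwise the torsor of $\xi$ is obstructed by Lemma~\ref{lem:torsors}(a). Let $S$ be the finite set of places where $\xi_v\neq0$, and let $F_v$ be a splitting field of $\xi_v$. Over the field $L$ given by Proposition~\ref{prop:persist}, the torsor has points everywhere locally and is obstructed. For the second claim, apply the same argument to all nonzero elements of the subgroup at once, using Lemma~\ref{lem:torsors}(b).
\end{proof}

\section{Subvarieties of abelian varieties}\label{sec:subvarieties}

Proposition~\ref{prop:persist} makes no use of a group structure on $X$, so the construction applies to any obstructed subvariety. Since a subvariety with no point over some $p$-adic completion is obstructed, Theorem~\ref{thm:subvarieties} is a special case of the following result.

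\begin{thm}
Let $X$ be a closed subvariety of an abelian variety over a number field $K$, and suppose that $X$ is obstructed over $K$. Then $X(\Omega)=\emptyset$ for some locally algebraically closed extension $\Omega/K$. If $X$ is geometrically integral, then it violates the Hasse principle over every sufficiently large finite subextension of $\Omega/K$.
\end{thm}
\begin{proof}
Choose finite sets $S_0\subseteq S_1\subseteq\cdots$ whose union is the set of all places of $K$. Repeated use of Proposition~\ref{prop:persist} gives a tower $K=K_0\subseteq K_1\subseteq\cdots$ which satisfies condition (1) in the proof of Theorem~\ref{thm:main}, and such that $X$ is obstructed over every $K_j$. Its union $\Omega$ is locally algebraically closed, and $X(\Omega)=\bigcup_jX(K_j)=\emptyset$.

If $X$ is geometrically integral, then $X(K_v)\neq\emptyset$ for all but finitely many $v$, by the Lang--Weil estimates and Hensel's lemma. At each remaining place, $X$ has a point over a finite extension of $K_v$. By (1), there is therefore a $j$ such that $X$ has points over every completion of $K_j$. Then $X$ violates the Hasse principle over every number field between $K_j$ and $\Omega$.
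\end{proof}

\end{document}
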